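\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Far}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\den}{\operatorname{den}}

\newenvironment{proof}{\begin{trivlist}\item{\bf{Proof.}}}
  {\hfill\rule{2mm}{2mm}\end{trivlist}}

\title{Hurwitz zeta values and the Chowla--Milnor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
Let $k\geq 2$ be an integer. The Chowla--Milnor conjecture predicts
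that the numbers $\zeta(k,a/q)-(-1)^k\zeta(k,1-a/q)$ span a
$\QQ$-vector space of dimension $\varphi(q)/2$. We prove that this
dimension is at least of order $q^{2/3}/\log q$. The previous bound
was of order $\log q$. We also prove that $\zeta(k,x)$ is irrational
for all but $O(k(\log Q)^2)$ of the rational numbers $x\in(0,1)$ with
denominator at most $Q$. Both results come from one inequality for
determinants attached to a difference equation.
\end{abstract}
\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Pour $k\geq 2$ fixé, les nombres $\zeta(k,a/q)-(-1)^k\zeta(k,1-a/q)$
engendrent sur $\QQ$ un espace de dimension au moins de l'ordre de
$q^{2/3}/\log q$. De plus, $\zeta(k,x)$ est irrationnel pour tous les
rationnels $x\in(0,1)$ de dénominateur au plus $Q$, à
$O(k(\log Q)^2)$ exceptions près.
\end{abstract}

\section*{Introduction}

The ordinary generating series of the Bernoulli numbers diverges, but
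it is the asymptotic expansion of a classical function. If
$\zeta(k,t)=\sum_{n\geq 0}(t+n)^{-k}$ is the Hurwitz zeta function,
then
\[
  \zeta(2,t+1)\sim\sum_{n\geq 0}B_n\,t^{-n-1}\qquad(t\to+\infty).
\]
The continued fractions, orthogonal polynomials and Hankel
determinants of this series, whose $q$-analogues were obtained by
Chapoton and Zeng \cite{CZ}, are therefore tools for approximating
zeta values. Prévost \cite{Pre} recovered Apéry's theorems from this
point of view, and Fauzan's recent proof of the irrationality of
$\zeta(5)$ rests on a Hankel determinant built from Bernoulli numbers
\cite{Fau}. The functional equation of the generating series in
\cite[\S 1]{CZ} has as classical limit the case $k=2$ of
\[
  \zeta(k,t+1)=\zeta(k,t)-t^{-k}.
\]
This difference equation is our starting point.

Little is known about the numbers $\zeta(k,x)$ for an integer
$k\geq2$ and a rational $x\in(0,1)$. Write
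\[
  \zeta^{\pm}(k,x)=\zeta(k,x)\pm(-1)^k\zeta(k,1-x).
\]
The number $\zeta^+(k,x)$ is an algebraic multiple of $\pi^k$, and it
is nonzero if $x\neq1/2$. One of $\zeta(k,x)$ and $\zeta(k,1-x)$ is
then transcendental, but this does not say which, and it says nothing
about $\zeta^-(k,x)$. The Chowla--Milnor conjecture \cite{Mil,GMR}
asserts that, for $q\geq3$, the $\varphi(q)$ numbers $\zeta(k,a/q)$
with $0<a<q$ and $\gcd(a,q)=1$ are linearly independent over $\QQ$.
Calegari, Dimitrov and Tang proved it for $k=2$ and $q=3,6$
\cite{CDT}. The conjecture implies that the $\QQ$-span $V_k^-(q)$ of
the corresponding numbers $\zeta^-(k,a/q)$ has dimension
$\varphi(q)/2$. The best general lower bound known to us is
$(1/\log 2-o(1))\log q$, due to Lai and Li \cite{LL}.

Our first aim is to replace this logarithm by a power. We prove that,
for an absolute constant $c>0$ and all $q\geq q_0(k)$,
\[
  \dim_\QQ V_k^-(q)\;\geq\; c\,k^{-1/3}\,\frac{q^{2/3}}{\log q}
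\]
(Theorem \ref{CM}).

Our second aim concerns the values taken one at a time. There are
about $3Q^2/\pi^2$ rational numbers in $(0,1)$ with denominator at
most $Q$. We prove that $\zeta(k,x)$ is algebraic of degree at most $d$
for no more than
\[
  C\,k\,d^3(\log Q)^2
\]
of them, with $C$ absolute, and likewise for $\zeta^-(k,x)$ (Theorem
\ref{alg}). In particular $\sum_{n\geq0}(qn+1)^{-k}$ is irrational for
all but $O(k(\log Q)^2)$ integers $q\leq Q$. We also show that, for
almost all rational $x$, the numbers $\zeta(2,x),\dots,\zeta(k,x)$
satisfy no polynomial relation of a given degree (Theorem \ref{rel}).
Bounds of a similar shape occur in the counting of algebraic points on
transcendental curves, after Bombieri and Pila \cite{BP}; see
\cite{Sur,Mas,Bes}. There, the height of the \emph{value} has to be
bounded too. Here it is arbitrary, because the difference equation
turns one exceptional point $x$ into infinitely many points $x+i$.

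The method is Schneider's, in the form of Laurent's interpolation
determinants \cite{Lau}. Several of its ingredients are borrowed.
Removing the denominators of harmonic sums by a polynomial factor is a
standard device in the study of zeta values; see \cite{Fis,LL}. Several
dilations of one series are used together in \cite{FSZ}, for a
different purpose. Our non-vanishing argument is a relative of
Shidlovsky's lemma, combined with a choice of subspace in the manner of
Harder and Narasimhan. A difference equation is also used to prove the
non-vanishing of Hankel determinants in \cite[\S 5]{FLSZ}.

Section \ref{nota} introduces the series and the polynomial factors.
Section \ref{interp} solves an interpolation problem, and Section
\ref{dets} deduces the main inequality from it. The three remaining
sections apply this inequality to algebraic values, to polynomial
relations and to the spaces $V_k^-(q)$.

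The conjecture itself remains open: the exponent $2/3$ falls short of
$1$, and we say nothing about relations between the numbers $\zeta^+$
and $\zeta^-$. Nor do we locate the exceptional points, so no
prescribed value is shown to be irrational.

\section{Notations}
\label{nota}

Throughout, $Q\geq3$, and $\Far_Q$ is the set of rational numbers in
$(0,1)$ with denominator at most $Q$. The letter $C$ denotes absolute
positive constants, not always the same. In Sections \ref{nota} to
\ref{dets}, an integer $K$ tends to infinity, and the constants in the
symbols $O$ may depend on all the data except $K$. We write
$v^+=\max(v,0)$.

A \emph{series of level $Q$} is a function
\begin{equation}
  F(t)=\sum_{n\geq0}f^+(t+n)+\sum_{n<0}f^-(t+n),
\end{equation}
where $f^\pm\in\QQ(t)$ are $O(t^{-2})$ at infinity and have a least
common denominator of the form $\prod_\beta(t+\beta)^{k_\beta}$. The
$\beta$ are required to be rational numbers in $[0,1)$ with denominator
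at most $Q$. The \emph{weight} of $F$ is $w(F)=\sum_\beta k_\beta$, and
its \emph{jump} is $g=f^+-f^-$. A point $x$ is \emph{regular} if no
$x+\beta$ is an integer. One has
\begin{equation}
  \label{diff}
  F(t+1)=F(t)-g(t).
\end{equation}
Hence, if $x$ is regular and $y=x+i$ with $i\in\NN$,
\begin{equation}
  \label{harm}
  F(y)=F(x)-H(y),\qquad H(y)=\sum_{n=1}^{i}g(y-n).
\end{equation}
For fixed $x$, the sums $H(y)$ are bounded.

The function $\zeta(k,t)$ corresponds to $f^+=t^{-k}$ and $f^-=0$. The
function $\zeta^-(k,t)$ corresponds to $f^+=-f^-=t^{-k}$. Both have
weight $k$.

For an integer $T\geq1$, put
\begin{equation}
  \Pi_T(u)=\frac{1}{(2T+1)!}\prod_{n=-T}^{T}(u+n),\qquad
  L_T=\operatorname{lcm}(1,\dots,2T+1)\leq e^{CT}.
\end{equation}

\begin{lemma}
  \label{binom}
  Let $P(u)$ be either $\Pi_T(u)$ or $\Pi_T(u)/(u+n)$ with $|n|\leq T$.
  Then $|P(u)|\leq e^{2T}$ for complex $|u|\leq T$. If $b$ is a positive
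  integer with $bu\in\ZZ$, then the numbers
  \[
    L_T\,b^{4T+2}P(u)\qquad\text{and}\qquad
    b^{M}\prod_{\ell\mid b}\ell^{\lfloor M/(\ell-1)\rfloor}\binom uj
    \quad(0\leq j\leq M)
  \]
  are integers. Here $\ell$ runs over primes.
\end{lemma}
\begin{proof}
  The first claim follows from $(2T)^{2T+1}/(2T+1)!\leq e^{2T}$. At a
  prime $\ell\nmid b$, the number $u$ is integral, and so are the
  binomial coefficients with upper entry in $u+\ZZ$. We have
  $\Pi_T(u)=\binom{u+T}{2T+1}$ and
  \[
    \frac{\Pi_T(u)}{u+n}=\binom{u+T}{T-n}\binom{u+n-1}{T+n}
    \Big/\left((2T+1)\binom{2T}{T+n}\right).
  \]
  The last denominator divides $L_T$, as one sees by expanding the
  beta integral for its inverse. At a prime $\ell\mid b$, it is enough
  to use $v_\ell(j!)\leq\lfloor j/(\ell-1)\rfloor\leq j$.
\end{proof}

Fix an integer $\theta\geq2$. With a series $F$ we associate the
polynomial
\begin{equation}
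  Z_F(t)=\prod_\beta\Pi_T(t+\beta)^{k_\beta},\qquad T=\theta K+3.
\end{equation}
It has degree $w(F)(2T+1)$, and it does not vanish at regular points.

\begin{lemma}
  \label{mult}
  Let $F$ be a series of level $Q$ and weight $w$.
  \begin{enumerate}
  \item The function $Z_FF$ is holomorphic on the closed disc
    $|t|\leq\theta K$. On this disc, $|Z_F|\leq e^{2wT}$ and
    $|Z_FF|=O(Ke^{2wT})$.
  \item There is a positive integer $D_F$, with
    $\log D_F\leq CwT\log Q+O(1)$, that has the following property. If
    $x\in\Far_Q$ is regular with denominator $b$, and $y=x+i$ with
    $0\leq i<K$, then $Z_F(y)$ and $Z_F(y)H(y)$ become integers when
    multiplied by $D_F\,b^{(4T+2)w}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Expand $f^\pm$ in partial fractions. For $|n|\leq T$, the product
  $Z_F(t)f^\pm(t+n)$ is a linear combination, with fixed rational
  coefficients, of products of $w$ polynomials of the kind in Lemma
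  \ref{binom}, taken at the points $u=t+\beta$. On the disc we have
  $|t+\beta|\leq T$, and the terms of $F$ with $|n|>T$ have a bounded
  holomorphic sum. This proves the first claim. For the second, apply
  Lemma \ref{binom} with the integers $b\den(\beta)$. One can take for
  $D_F$ a fixed multiple of
  $\prod_\beta(L_T\den(\beta)^{4T+2})^{k_\beta}$.
\end{proof}

\section{Interpolation}
\label{interp}

The following data are fixed in this section and the next.
\begin{itemize}
\item Series $F_1,\dots,F_\nu$ of level $Q$, whose jumps
  $g_1,\dots,g_\nu$ are linearly independent over $\QQ$. We write $F$,
  $g$ and $H$ for the corresponding vectors.
\item A nonzero finite-dimensional $\QQ$-subspace $E$ of $\CC$, with a
  chosen basis.
\item A finite set $I\subset\NN^\nu$, different from $\{0\}$ and
  nonempty, such that $\alpha\in I$ and $\alpha'\leq\alpha$ imply
  $\alpha'\in I$.
\item A set $\cX\subset\Far_Q$ of $s\geq1$ points, regular for every
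  $F_\lambda$.
\end{itemize}
Let $V$ be the $\QQ$-vector space of polynomials in
$X=(X_1,\dots,X_\nu)$ whose basis consists of the monomials
$e=\eta X^\alpha$, with $\eta$ in the basis of $E$ and $\alpha\in I$.
Put
\[
  m=\dim_\QQ V,\qquad
  w=\max_{\alpha\in I}\sum_\lambda\alpha_\lambda w(F_\lambda).
\]
For $x\in\cX$, let $\ev_x:V\to\CC$ be the $\QQ$-linear map
$P\mapsto P(F(x))$. Finally, let $\rho$ be a real number such that
\begin{equation}
  \label{rho}
  \dim_\QQ\ev_x(V)\leq\rho\quad\text{for all }x\in\cX,
\end{equation}
and put $\mu=\rho/m$.

\subsection{Stable subspaces}

A $\QQ$-subspace $U$ of $V$ is \emph{stable} if it is preserved by all
the operators $\partial_\lambda=\partial/\partial X_\lambda$. It is
then invariant under rational translations of $X$. If $U\neq0$, it
contains a nonzero constant.

Define an operator on $\QQ(t)\otimes V$ by
\[
  (\tau A)(t,X)=A(t+1,X-g(t)).
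\]
By \eqref{diff},
\begin{equation}
  \label{shift}
  (\tau A)(t,F(t))=A(t+1,F(t+1)).
\end{equation}
The next lemma belongs to the Galois theory of difference equations
\cite{PS}. We give a direct proof.

\begin{lemma}
  \label{galois}
  Every $\QQ(t)$-subspace of $\QQ(t)\otimes V$ preserved by $\tau$ is
  of the form $\QQ(t)\otimes U$, with $U$ stable.
\end{lemma}
\begin{proof}
  We first note that no nontrivial rational combination of the
  $g_\lambda$ equals $h(t+1)-h(t)$ with $h\in\QQ(t)$. Indeed, such a
  combination is nonzero, vanishes at infinity and has its poles in
  $(-1,0]$. On the other hand, $h(t+1)-h(t)$ is either a polynomial or
  has two distinct poles that differ by an integer.

  Suppose that the subspace has dimension $r\geq1$. Let
  $Y=\bigwedge^rV$, and let $\omega\in\QQ(t)\otimes Y$ be the exterior
  product of a basis of the subspace. The $\partial_\lambda$ act on $Y$
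  as commuting nilpotent operators, and
  \[
    \tau\omega=\exp\Bigl(-\sum_\lambda g_\lambda(t)\partial_\lambda\Bigr)
    \,\omega(t+1)
  \]
  is a $\QQ(t)$-multiple of $\omega$. Put $Y_0=0$, and let $Y_{j+1}$ be
  the set of $v\in Y$ with $\partial_\lambda v\in Y_j$ for all
  $\lambda$. Take the least $j$ such that $\omega\in\QQ(t)\otimes Y_j$.
  Scale $\omega$ so that one of its coordinates in $Y_j/Y_{j-1}$ equals
  $1$. On this quotient $\tau$ is just the shift of $t$. Hence
  $\tau\omega=\omega$, and the image of $\omega$ in the quotient is
  periodic, so constant. Thus $\omega=v+\omega'(t)$ with
  $v\in Y_j\setminus Y_{j-1}$ and $\omega'\in\QQ(t)\otimes Y_{j-1}$.

  If $j\geq2$, the equation $\tau\omega=\omega$ gives
  \[
    \omega'(t+1)-\omega'(t)\equiv\sum_\lambda g_\lambda(t)\,\partial_\lambda v
    \pmod{\QQ(t)\otimes Y_{j-2}}.
  \]
  By the first paragraph, every $\partial_\lambda v$ lies in $Y_{j-2}$.
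  Then $v\in Y_{j-1}$, a contradiction. So $j=1$: the vector $\omega$
  is constant and is killed by every $\partial_\lambda$. This says that
  the subspace is defined over $\QQ$ and stable.
\end{proof}

\subsection{Prescribing the values}

For $e=\eta X^\alpha$, put $Z_e=\prod_\lambda Z_{F_\lambda}^{\alpha_\lambda}$.
Its degree is at most $z=w(2T+1)$. Consider the module and the set of
points
\[
  \cM=\bigoplus_e Z_e\,\QQ[t]\,e,\qquad
  \cY=\{x+i:\ x\in\cX,\ 0\leq i<K\}.
\]
The set $\cY$ has $W=sK$ elements. In formulas involving $y\in\cY$, the
letter $x$ denotes the fractional part of $y$. The degree of an element
of $\QQ[t]\otimes V$ always means its degree in $t$.

For $A\in\QQ[t]\otimes V$ and $y\in\cY$, put
$A^{[y]}=A(y,X-H(y))\in V$. By \eqref{harm},
\begin{equation}
  \label{value}
  A(y,F(y))=\ev_x(A^{[y]}).
\end{equation}

Let $U$ be stable and let $\cM_U=\cM\cap(\QQ[t]\otimes U)$. Consider
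the map
\begin{equation}
  \label{onto}
  \cM_U\longrightarrow\bigoplus_{y\in\cY}\ev_x(U),\qquad
  A\longmapsto\bigl(A(y,F(y))\bigr)_y.
\end{equation}
It is onto, by Lagrange interpolation: $\cM_U$ contains
$(\prod_eZ_e)\,\QQ[t]\otimes U$, and no $Z_e$ vanishes on $\cY$. Its
kernel $\cK_U$ is a $\QQ[t]$-module. The codimension of $\cK_U$ in
$\QQ[t]\otimes U$ is
\begin{equation}
  \label{delta}
  \delta(U)=\sum_{u\in\QQ}\sum_{j\geq1}\dim\pi_{u,j}(U)
  +K\sum_{x\in\cX}\dim\ev_x(U).
\end{equation}
Here $\pi_{u,j}$ is the projection onto the coordinates $e$ for which
$Z_e$ vanishes to order at least $j$ at $u$. The first term is the
codimension of $\cM_U$, computed from Taylor expansions at the zeros of
the $Z_e$, which are all rational.

Call \emph{type} of $U$ the list of the dimensions of its images under
all coordinate projections and under all the maps $\ev_x$. By
\eqref{delta}, the type determines $\dim U$ and $\delta(U)$ for every
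$K$. There are finitely many types. We fix, independently of $K$, a
finite set $\cU$ containing one stable subspace of each type.

\begin{theorem}
  \label{zero}
  For every $K$ there are a nonzero $U\in\cU$ and an integer $M$, with
  \[
    z+\mu sK\leq M\leq z+\mu sK+O(1),
  \]
  such that the map \eqref{onto} is still onto when restricted to the
  elements of degree less than $M$.
\end{theorem}
\begin{proof}
  Put $M_0=z+\lfloor\mu sK\rfloor+1$. Choose $U\in\cU$ that maximizes
  $M_0\dim U-\delta(U)$. It then maximizes this quantity among all
  stable subspaces. Since $\delta(V)\leq mz+\rho sK<mM_0$, the maximum
  is positive, and $U\neq0$.

  Let $A_1,\dots,A_r$ be a reduced basis of $\cK_U$, that is, a basis
  over $\QQ[t]$ whose leading coefficients form a basis of $U$ (see
  \cite[\S 6.3]{Kai}). Let $a_1\leq\dots\leq a_r$ be the degrees. Then
  \begin{equation}
    \label{reduced}
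    \sum_ia_i=\delta(U),\qquad
    \deg\sum_ip_iA_i=\max_i(\deg p_i+a_i)\quad(p_i\in\QQ[t]).
  \end{equation}

  We claim that there is a nonzero polynomial $D$, of degree at most a
  constant $c_0$ independent of $K$, such that $A\mapsto D\,\tau A$
  maps $\cK_U$ into itself. We take for $D$ the product of three
  factors.
  \begin{itemize}
  \item The first is a common denominator of the $g^\alpha$ for
    $\alpha\in I$. It puts $D\,\tau A$ in $\QQ[t]\otimes U$.
  \item The second is a product of a bounded number of factors
    $t+\beta-T$. The coordinate of $\tau A$ on a monomial $e'$ involves
    only the coordinates $A_e(t+1)$ with $e$ a multiple of $e'$, and
    these are divisible by $Z_{e'}(t+1)$. Since
    $(u-T)\Pi_T(u+1)=(u+T+1)\Pi_T(u)$, this factor can be chosen to put
    $D\,\tau A$ in $\cM$.
  \item The third is $\prod_{x\in\cX}(t-x-K+1)$. By \eqref{shift}, it
    makes $(D\,\tau A)(y,F(y))$ vanish for every $y\in\cY$.
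  \end{itemize}
  This proves the claim. As $g$ is bounded at infinity, we also have
  $\deg(D\,\tau A)\leq\deg A+c_0$.

  Suppose that $a_{p+1}>a_p+c_0$ for some $p$ with $0<p<r$. By
  \eqref{reduced}, the $\QQ(t)$-span of $A_1,\dots,A_p$ is preserved by
  $\tau$. By Lemma \ref{galois}, it equals $\QQ(t)\otimes U'$ with $U'$
  stable. Then $A_1,\dots,A_p$ is a reduced basis of $\cK_{U'}$, so that
  $\delta(U')=a_1+\dots+a_p$. The maximality of $U$ gives
  \[
    \sum_{i>p}(M_0-a_i)\geq0,\qquad\text{hence}\qquad a_{p+1}\leq M_0.
  \]
  The same conclusion holds for $p=0$, with $U'=0$. Taking the last
  such gap, or $p=0$ if there is none, we get $a_r\leq M_0+mc_0$.

  By cancelling leading coefficients, every element of $\cM_U$ can be
  reduced modulo $\cK_U$ to an element of degree less than $a_r$. So
  $M=M_0+mc_0$ is suitable.
\end{proof}

\section{Determinants}
\label{dets}

\begin{theorem}
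  \label{main}
  With the data of Section \ref{interp} and an integer $\theta\geq2$,
  put
  \[
    \mu=\frac\rho m,\qquad\sigma=\mu+\frac{2w\theta}{s},
  \]
  and suppose that $\sigma<1$. Then
  \begin{equation}
    \label{fine}
    (1-\sigma)^2\log\theta\leq
    m\mu^2\log\frac{CQ^2(\log Q)^2}{\mu s}+Cm\sigma(\sigma-\mu)\log Q.
  \end{equation}
  In particular, if $\mu s\geq1$, then
  \begin{equation}
    \label{crude}
    (1-\sigma)^2\log\theta\leq Cm\sigma^2\log Q.
  \end{equation}
\end{theorem}

The constants $C$ are absolute. In particular, they do not depend on
the coefficients of the linear relations behind \eqref{rho}.

\begin{proof}
  Take $U$ and $M$ as in Theorem \ref{zero}. We have
  $M=\sigma sK+O(1)$, so $M<W$ for large $K$. Let $\cA$ be the space of
  elements of $\cM$ of degree less than $M$. It has the basis
  \begin{equation}
    \label{basis}
    \binom tjZ_e\,e,\qquad 0\leq j<J_e=M-\deg Z_e,
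  \end{equation}
  where $\mu sK\leq J_e\leq M$. Its dimension $N$ is at most $mM$. We
  construct a nonzero determinant of size $N$, and bound it from below
  and from above.

  \medskip
  $\bullet$ \emph{Construction.} Choose a nonzero constant $\eta\in U$.
  For $x\in\cX$, put
  \[
    R_x=U\cap\ker\ev_x,\qquad S_x=\QQ\eta\oplus R_x.
  \]
  Choose a linear form $\psi_x\in V^*$ that vanishes on $R_x$ and equals
  $1$ at $\eta$. Choose also a basis of the annihilator $S_x^\perp$, and
  a basis of $V^*$. We make these choices in advance for each nonzero
  member of $\cU$. All the forms then lie in a finite set $\Psi$ that
  does not depend on $K$. A \emph{rational row} is a linear form on
  $\cA$ of the shape $A\mapsto\psi(A^{[y]})$, with $\psi\in\Psi$ and
  $y\in\cY$.

  Let $\cA_0$ be the set of $A\in\cA$ such that $A^{[y]}\in S_x$ for all
  $y\in\cY$. Let $(r_y)\in\QQ^{\cY}$. By Theorem \ref{zero}, there is
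  $A\in\cA\cap\cM_U$ with $A(y,F(y))=r_y\eta$ for all $y$. By
  \eqref{value}, $A^{[y]}\in r_y\eta+R_x$. Hence the $W$ rows
  \[
    \Lambda_y:A\longmapsto\psi_x(A^{[y]})
  \]
  are linearly independent on $\cA_0$.

  We now form a basis of $\cA^*$ from rational rows. First take a basis
  of the annihilator of $\cA_0$, among the rows with
  $\psi\in S_x^\perp$. Next add the rows $\Lambda_y$. Finally complete
  the family with other rational rows. This is possible because $M<W$,
  so that the $A^{[y]}$ determine $A$. Let $\Delta\in\QQ^\times$ be the
  determinant of these $N$ rows in the basis \eqref{basis}.

  The form $\ev_x-\eta\psi_x$ vanishes on $S_x$. Therefore the
  \emph{analytic row} $A\mapsto A(y,F(y))$ differs from $\eta\Lambda_y$
  by a complex combination of the rows chosen first. Replacing each
  $\Lambda_y$ by the analytic row thus changes $\Delta$ into
  $\eta^W\Delta$.

  \medskip
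  $\bullet$ \emph{Lower bound.} Consider a rational row at a point $y$
  with denominator $b$, and the column $(e,j)$ with $e=\eta'X^\alpha$.
  The entry is $\binom yj$ times a fixed rational combination of the
  numbers $Z_e(y)H(y)^{\alpha'}$ with $\alpha'\leq\alpha$. Multiply the
  row by a fixed integer and by
  \[
    b^{M+(4T+2)w}\prod_{\ell\mid b}\ell^{\lfloor M/(\ell-1)\rfloor}.
  \]
  Multiply the column by $\prod_\lambda D_{F_\lambda}^{\alpha_\lambda}$.
  By Lemmas \ref{binom} and \ref{mult}, all the entries become integers.
  We have $\sum_{\ell\mid b}(\log\ell)/(\ell-1)\leq\log\log Q+C$, as one
  sees by separating the primes below and above $\log Q$. Put
  $\kappa=\log Q+\log\log Q+C$. Since $\Delta\neq0$,
  \begin{equation}
    \label{lower}
    \log|\Delta|\geq-mM\bigl(M\kappa+Cw\theta K\log Q\bigr)+O(K).
  \end{equation}

  \medskip
  $\bullet$ \emph{Upper bound.} Use the analytic rows in place of the
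  $\Lambda_y$, and use the basis $(t/K)^jZ_e\,e$ in place of
  \eqref{basis}. The change of basis is triangular, so the new
  determinant $\Delta'$ satisfies
  \begin{equation}
    \label{change}
    \eta^W\Delta=\Delta'\prod_e\prod_{j<J_e}\frac{K^j}{j!}.
  \end{equation}
  By Lemma \ref{mult}, there is a number $G=K^{O(1)}e^{2wT}$ that bounds
  the entries of the rational rows, and also the holomorphic functions
  $Z_e(t)\,e(F(t))$ on the disc $|t|\leq\theta K$. By Cauchy's
  inequalities,
  \[
    (t/K)^jZ_e(t)\,e(F(t))=\sum_{n\geq0}c_{e,j,n}\,(t/K)^n,\qquad
    |c_{e,j,n}|\leq G\,\theta^{-(n-M)^+},
  \]
  because $j<M$.

  Insert these series in the $W$ analytic rows, and expand $\Delta'$ by
  multilinearity. Each row receives an index $n$, and a term vanishes
  unless the $W$ indices are distinct. In increasing order they can be
  written $p+n_p$, with $0\leq p<W$ and $n_p\geq0$. We have $0<y/K<1$,
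  \[
    (p+n-M)^+\geq(p-M)^++(n-M)^+,\qquad
    \sum_{n\geq0}\theta^{-(n-M)^+}\leq M+2.
  \]
  Consequently
  \[
    |\Delta'|\leq N!\,W!\,G^N(M+2)^W\,\theta^{-\sum_{p<W}(p-M)^+},
  \]
  and so
  \begin{equation}
    \label{upper}
    \log|\Delta'|\leq2w\theta K\,mM-\tfrac12(W-M)^2\log\theta+O(K\log K).
  \end{equation}

  It remains to estimate the product in \eqref{change}. Put
  $h(v)=v^2(3-2\log v)/4$. By Stirling's formula,
  \[
    \sum_{j<J_e}\log\frac{K^j}{j!}=K^2h(J_e/K)+O(K\log K).
  \]
  Since $h'(v)=v(1-\log v)\leq1$ and $\mu s\leq J_e/K\leq\sigma s+O(1/K)$,
  \begin{equation}
    \label{stirling}
    \sum_e\sum_{j<J_e}\log\frac{K^j}{j!}\leq
    mK^2\bigl(h(\mu s)+(\sigma-\mu)s\bigr)+O(K\log K).
  \end{equation}

  \medskip
  $\bullet$ \emph{Comparison.} Combine \eqref{lower}--\eqref{stirling},
  divide by $(sK)^2/2$, and let $K$ tend to infinity. As
  $w\theta/s=(\sigma-\mu)/2$, we get
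  \begin{multline*}
    (1-\sigma)^2\log\theta\leq2m\sigma^2\kappa
    +m\mu^2\bigl(\tfrac32-\log(\mu s)\bigr)\\
    +Cm\sigma(\sigma-\mu)\log Q+\frac{2m(\sigma-\mu)}{s}.
  \end{multline*}
  Now $1/s\leq\sigma$, $\sigma^2\leq\mu^2+2\sigma(\sigma-\mu)$ and
  $\kappa\leq C\log Q$. This gives \eqref{fine}, and \eqref{crude}
  follows at once.
\end{proof}

\section{Algebraic values}

In the first application there is only one series, and $V$ contains
many of its powers.

\begin{theorem}
  \label{alg}
  Let $F$ be a series of level $Q$ with nonzero jump, and let $d\geq1$.
  The number of regular $x\in\Far_Q$ for which $F(x)$ is algebraic of
  degree at most $d$ does not exceed
  \[
    C\,w(F)\,d^3(\log Q)^2.
  \]
  In particular, for every $k\geq2$, each of $\zeta(k,x)$ and
  $\zeta^-(k,x)$ is algebraic of degree at most $d$ for no more than
  $Ckd^3(\log Q)^2$ elements $x$ of $\Far_Q$.
\end{theorem}
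\begin{proof}
  Let $\cX$ be the set to be counted, and let $s$ be its size. Put
  $m=\lceil C_1d^2\log Q\rceil$, where $C_1\geq4$ is an absolute
  constant to be chosen. Take for $V$ the polynomials in $\QQ[X]$ of
  degree less than $m$, so that $w\leq m\,w(F)$. Since
  $\ev_x(V)\subset\QQ(F(x))$, we can take $\rho=d$. Take $\theta=2$.

  Suppose that $s\geq4m^2w(F)/d$. Then $4w/s\leq d/m=\mu$, so
  $\sigma\leq2\mu\leq1/2$. Also $\mu s\geq1$. Inequality \eqref{crude}
  gives
  \[
    \frac{\log2}{4}\leq\frac{4Cd^2\log Q}{m}\leq\frac{4C}{C_1},
  \]
  which is false for $C_1$ large. Hence $s<4m^2w(F)/d$, which is the
  required bound.
\end{proof}

With $d=1$, we see that for all but $O(k(\log Q)^2)$ integers $q\leq Q$,
\emph{every} number $\zeta(k,a/q)$ with $0<a<q$ and $\gcd(a,q)=1$ is
irrational. With $d=\lfloor Q^{2/3}/\log Q\rfloor$, we see that for all
but a proportion $O(k/\log Q)$ of the $x\in\Far_Q$, the number
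$\zeta(k,x)$ is transcendental or has degree greater than $d$.

The series $\zeta(k,t)-\zeta(k,t+1/2)$, taken at $t=a/(2q)$, gives the
same conclusions for the alternating sums
$\sum_{n\geq0}(-1)^n(qn+a)^{-k}$.

\section{Polynomial relations}

When there is only one relation at each point, $\mu$ is close to $1$,
and we need the precise form \eqref{fine}.

\begin{theorem}
  \label{rel}
  Let $k\geq2$ and $d\geq1$, and let $E$ be a nonzero
  finite-dimensional $\QQ$-subspace of $\CC$. Put
  $m=\binom{d+k-1}{d}\dim_\QQ E$. For $Q\geq Q_0(k,d,m)$, there are at
  most
  \[
    Q^{2-1/(3m^3)}
  \]
  elements $x\in\Far_Q$ such that $(\zeta(2,x),\dots,\zeta(k,x))$ is a
  zero of some nonzero polynomial of total degree at most $d$ with
  coefficients in $E$. The polynomial may depend on $x$.
\end{theorem}
\begin{proof}
  The jumps $t^{-2},\dots,t^{-k}$ are linearly independent. Take for
  $V$ the space of the polynomials in the statement, so that $w=kd$.
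  Let $\cX$ be the set to be counted. We can take $\rho=m-1$.

  Suppose that $s>Q^{2-1/(3m^3)}$, and put $\theta=\lfloor\sqrt s\rfloor$.
  Then $Q<s\leq Q^2$. As $Q\to\infty$, we have $\sigma-\mu=O(Q^{-1/2})$
  and $1-\sigma=1/m+o(1)$, with constants depending only on $k,d,m$. The
  left side of \eqref{fine} is at least
  \[
    \Bigl(\frac1{2m^2}+o(1)\Bigr)\log Q.
  \]
  The right side is at most
  \[
    m\log\frac{Q^2}{s}+O(\log\log Q)\leq\Bigl(\frac1{3m^2}+o(1)\Bigr)\log Q.
  \]
  This is impossible for large $Q$.
\end{proof}

For example, the numbers $1,\zeta(2,x),\dots,\zeta(k,x)$ are linearly
independent over $\QQ$ for almost all rational $x\in(0,1)$, ordered by
denominator. Taking for $E$ the span of $1,\pi,\dots,\pi^n$, one gets
the same statement for relations whose coefficients are polynomials in
$\pi$ of bounded degree.

\section{A theorem of Chowla--Milnor type}

In the last application $V$ consists of polynomials of degree at most
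one, but there are many series. They are obtained from $\zeta^-(k,t)$
by translations and dilations that preserve $\frac1q\ZZ$.

We use one known fact, a consequence of the distribution relations
\cite[\S 4]{LL}: for $k\geq2$, $q\geq3$ and $0<a<q$, the number
$\zeta^-(k,a/q)$ belongs to $V_k^-(q)$, even if $\gcd(a,q)>1$. Together
with \eqref{diff}, it gives
\begin{equation}
  \label{inside}
  \zeta^-(k,n/q)\in\QQ+V_k^-(q)\qquad(n\in\ZZ,\ q\nmid n).
\end{equation}

\begin{theorem}
  \label{CM}
  There is an absolute constant $c>0$ such that, for every $k\geq2$ and
  all $q\geq q_0(k)$,
  \[
    \dim_\QQ V_k^-(q)\geq c\,k^{-1/3}\,\frac{q^{2/3}}{\log q}.
  \]
\end{theorem}
\begin{proof}
  Put $R=\varepsilon(q/k^2)^{1/3}$, where $\varepsilon\in(0,1)$ is an
  absolute constant to be chosen. We assume that $q$ is large in terms
  of $k$ and $\varepsilon$. Take
  \[
    \cX=\{a/q:\ 1\leq a\leq q/2\},\qquad s=\lfloor q/2\rfloor,\qquad Q=q^2.
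  \]

  Consider the pairs $(p,b)$, where $p$ is a prime with $R<p\leq2R$ and
  $p\nmid q$, and $b$ is an integer with $0\leq b<q$ such that
  \begin{equation}
    \label{avoid}
    q\nmid pa+b\qquad(1\leq a\leq q/2).
  \end{equation}
  For each $p$ there are $q-s$ values of $b$. For each pair, put
  \[
    F_{p,b}(t)=\zeta^-(k,pt+b/q).
  \]
  Splitting the index of summation modulo $p$ shows that this is a
  series of level $Q$ and weight $kp$, with
  \[
    f^+=-f^-=p^{-k}\sum_{j=0}^{p-1}\Bigl(t+\frac{b+jq}{pq}\Bigr)^{-k}.
  \]
  By \eqref{avoid}, every point of $\cX$ is regular for it.

  The jumps of these series are linearly independent. Indeed, since
  $p\nmid q$, we can choose $j$ with $p\nmid b+jq$. For
  $\beta=(b+jq)/(pq)$, the number $q\beta$ then has denominator exactly
  $p$. Thus $\beta$ determines $p$, and then $b\equiv pq\beta\pmod q$.
  So $-\beta$ is a pole of the jump of $F_{p,b}$ and of no other jump.

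  Let $V$ be the $\QQ$-span of $1$ and of the variables $X_{p,b}$. Then
  $w\leq2kR$. At most three primes greater than $R$ divide $q$, and
  $\log R\sim\frac13\log q$. The prime number theorem therefore gives
  \begin{equation}
    \label{size}
    \frac{qR}{C\log q}\leq m\leq\frac{CqR}{\log q}.
  \end{equation}
  By \eqref{inside} and \eqref{avoid}, every $\ev_x(V)$ is contained in
  $\QQ+V_k^-(q)$.

  Put $\rho=mkR/q$, and suppose that $1+\dim_\QQ V_k^-(q)\leq\rho$. Then
  \eqref{rho} holds. Take $\theta=2$. We have $\mu=kR/q$, $\mu s\geq1$ and
  \[
    \sigma\leq\frac{kR}{q}+\frac{8kR}{s}\leq\frac{25kR}{q}\leq\frac12.
  \]
  By \eqref{crude} and \eqref{size},
  \[
    \frac{\log2}{4}\leq C\,\frac{qR}{\log q}\Bigl(\frac{kR}{q}\Bigr)^2\log q
    =C\,\frac{k^2R^3}{q}=C\varepsilon^3.
  \]
  We fix $\varepsilon$ so small that this is false. It follows that
  \[
    1+\dim_\QQ V_k^-(q)>\frac{mkR}{q}\geq\frac{kR^2}{C\log q}
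    =\frac{\varepsilon^2}{C}\,k^{-1/3}\,\frac{q^{2/3}}{\log q},
  \]
  which proves the theorem.
\end{proof}

\end{document}
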